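\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\Diff}{\mr{Diff}}\newcommand{\Top}{\mr{Top}}
\newcommand{\GL}{\mr{GL}}\newcommand{\Hom}{\mr{Hom}}
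\newcommand{\Ex}{\mr{Ex}^\infty}
\newcommand{\lra}{\longrightarrow}

\title{The homotopy groups of diffeomorphism groups are computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an algorithm which computes the homotopy groups $\pi_k(\Diff_\partial(M))$, $k \geq 1$, of the diffeomorphism group of a simply-connected compact spin manifold $M$ of dimension $d \geq 6$, $d \neq 7$. It works integrally and in all degrees, and applies in particular to discs and spheres. We deduce that triviality of smooth $M$-bundles over simply-connected finite complexes is decidable. We further prove that the homotopy groups of $\Top(d)$, and the homology groups of the Torelli spaces of $\#^g S^n \times S^n$, are computable.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact smooth manifold of dimension $d$, let $\Diff_\partial(M)$ be the topological group of its diffeomorphisms which are the identity near the boundary, and let $\Diff^\mr{id}_\partial(M)$ be the identity component. Brown \cite{Brown} showed that the homotopy groups of a simply-connected finite complex can be computed by an algorithm, and Nabutovsky and Weinberger \cite{NW} showed that the diffeomorphism problem for simply-connected closed manifolds of dimension at least $5$ is decidable. One may ask whether the classification of \emph{families} of manifolds is algorithmic too, and in the first place whether the groups $\pi_k(\Diff_\partial(M))$ are computable. As far as we know this has been open even for discs.

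Surgery and pseudoisotopy theory describe these groups only in a range of degrees bounded in terms of $d$, and the calculations which go beyond that range, such as \cite{KRWdiscs,KrRW}, are rational. Integrally, Kupers \cite{Kupers} proved that the groups are finitely generated for discs and closed $2$-connected manifolds of dimension $d \neq 4,5,7$, and Bustamante, Krannich and Kupers \cite{BKK} did so for closed manifolds of even dimension $d \geq 6$ with finite fundamental group. Finite generation does not provide an algorithm: one can list families of diffeomorphisms and the isotopies between them, but one does not know when to stop. The purpose of this paper is to show that a stopping point can be computed. Manifolds and maps are presented to the algorithm as semialgebraic sets, see Section \ref{sec:models}.

\begin{atheorem}\label{thm:main}
There is an algorithm which, given a simply-connected compact spin manifold $M$ of dimension $d \geq 6$, $d \neq 7$, and an integer $k \geq 1$, computes
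\begin{enumerate}[\indent (i)]
\item a finite presentation of $\pi_k(\Diff_\partial(M))$, with generators given by explicit families of diffeomorphisms, and
\item a finite complex with a $k$-connected map to $B\Diff^\mr{id}_\partial(M)$.
\end{enumerate}
\end{atheorem}

\begin{remark}
The spin condition is used only in Proposition \ref{prop:reduction}. Dimension $7$ is excluded because we use homological stability for handlebodies with an explicit range, which \cite{Perlmutter} provides for $d \geq 9$. We do not treat $\pi_0(\Diff_\partial(M))$ for general $M$, and we give no bound on the running time.
\end{remark}

\begin{acorollary}\label{cor:bundles}
There is an algorithm which, given $M$ as in Theorem \ref{thm:main} and a bundle with structure group $\Diff_\partial(M)$ over a simply-connected finite complex, decides whether the bundle is trivial.
\end{acorollary}

For the manifolds which occur in the proof we obtain the whole classifying space. Write $W_{g,1} = \#^g S^n \times S^n \setminus \mr{int}(D^{2n})$, and let $\mr{Tor}_\partial(W_{g,1}) \leq \Diff_\partial(W_{g,1})$ be the \emph{Torelli group}, the kernel of the action on $H_n(W_{g,1};\bZ)$.

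\begin{atheorem}\label{thm:torelli}
There is an algorithm which, given $k$, computes a finite complex with a $k$-connected map to any of the spaces
\[B\Diff_\partial(D^d) \quad (d \geq 6,\ d \neq 7), \qquad B\Diff_\partial(W_{g,1}),\ B\mr{Tor}_\partial(W_{g,1}) \quad (2n \geq 6,\ g \geq 1).\]
In particular their integral homology groups are computable in all degrees.
\end{atheorem}

By adding framings, in Section \ref{sec:framings} we deduce a result about the group $\Top(d)$ of homeomorphisms of $\bR^d$.

\begin{acorollary}\label{cor:top}
There is an algorithm which, given $d \geq 6$, $d \neq 7$, and $k \geq 1$, computes the abelian group $\pi_k(\Top(d))$.
\end{acorollary}

The method is the one by which Kupers and Randal-Williams \cite{KRW} proved that the cohomology of Torelli groups is algebraic. They isolate a property of groups which behaves like a Serre class, establish it for configuration spaces, carry it to spaces of self-embeddings by embedding calculus, and finally carry it across the Weiss fibration sequence, whose monodromy is trivial. We do this for the property of having a computable presentation. As in Kupers' proof of finite generation \cite{Kupers}, which builds on an idea of Weiss \cite{Weiss} and whose geometric outline we follow, the unknown term of the Weiss sequence is its fibre.

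There is an additional difficulty: our property is not inherited by subgroups or quotients. Upper bounds read off from a spectral sequence are therefore of no use, and all the maps involved must themselves be computable. On the other hand, we never need effective \emph{proofs} of the deep theorems which enter \cite{GK,GRW14,GRW18,BP,Perlmutter}. Each of them says that an explicit map is an isomorphism in an explicit range, and the inverse can then be found by exhaustive search.

\section{Effectivity}\label{sec:effectivity}

In this section we introduce effective groups, and show that they pass through exact sequences and fibrations. The distinction between objects which can be enumerated and objects which have been computed, and five lemmas relating them, go back to Sch\"on \cite{Schon} and Sergeraert \cite{Sergeraert}. Homology is taken with integer coefficients.

\begin{convention}
Every object below depends on a finite input, such as a manifold, a genus or a degree. To say that something can be computed means that a single algorithm does so for all inputs satisfying the stated hypotheses. The algorithm is not asked to verify these hypotheses. If a computably enumerable set is known to contain an element with some semi-decidable property, then such an element can be computed; we say that it is \emph{found by search}.
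\end{convention}

\subsection{Effective groups}

\begin{definition}
An \emph{enumerated group} is a group whose elements are named by a computably enumerable set of codes, so that products and inverses are computable on codes and equality of the named elements is semi-decidable. A homomorphism is \emph{computable} if it is computable on codes. An enumerated group is \emph{effective} if it is polycyclic and we can compute codes for a finite generating set, together with a finite presentation on these generators.
\end{definition}

The inverse of a computable isomorphism is computable, by search, so effectivity passes along such an isomorphism in both directions. An element of an effective group can be written as a word in the generators, again by search.

\begin{example}
Given a Turing machine, let $A \leq \bZ/2$ be the whole group if the machine halts, and zero otherwise. Then $A$ and $(\bZ/2)/A$ are finite enumerated groups, but neither is effective as a function of the machine.
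\end{example}

The following substitutes for the axioms of a Serre class.

\begin{lemma}\label{lem:five}\
\begin{enumerate}[\indent (a)]
\item Let $G \overset{f}\to H \leftarrow G'$ be computable homomorphisms of effective groups. Then $\ker(f)$, $\mr{im}(f)$ and $G \times_H G'$ are effective, and so is $H/\mr{im}(f)$ if $\mr{im}(f)$ is normal.
\item Let $G_1 \to G_2 \to G_3 \to G_4 \to G_5$ be an exact sequence of enumerated groups and computable homomorphisms. If $G_1,G_2,G_4,G_5$ are effective then so is $G_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For polycyclic groups given by finite presentations, there are algorithms which find a presentation of the subgroup generated by given elements, and generators for kernels and for intersections of subgroups \cite{BCRS}. This gives (a), since $G \times_H G'$ is the intersection of two graphs in $G \times G' \times H$.

By (a), in (b) we have an extension $1 \to A \to G_3 \to Q \to 1$ with $A$ and $Q$ effective. Lift the generators of $Q$ by search. Then write the relators of $Q$ evaluated on the lifts, and the conjugates of the generators of $A$ by the lifts and their inverses, as words in the generators of $A$. This yields the usual presentation of an extension.
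\end{proof}

\subsection{Effective Serre theory}

An \emph{enumerated space} is a simplicial set whose simplices form a computably enumerable set of integers, on which the dimension and the simplicial operators are computable. This class is closed under finite limits, path spaces, double mapping cylinders, bar constructions and Kan's functor $\Ex$, applied to computable maps. In particular a computable map can be replaced by a computable Kan fibration between enumerated Kan complexes, and we can form homotopy fibres and homotopy pullbacks.

The homology groups of an enumerated space $X$ are enumerated groups, named by cycles. Its homotopy groups, by which we always mean the $\pi_k$ with $k \geq 1$ at a given basepoint, are named by spherical simplices of $\Ex X$. Products, connecting homomorphisms and changes of basepoint are computed by searching for horn fillers. Thus the standard exact sequences and Hurewicz maps consist of computable homomorphisms. From now on spaces are enumerated and maps are computable, unless they are visibly topological.

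\begin{lemma}\label{lem:pullback}
If $X \to Z \leftarrow Y$ are based spaces with effective homotopy groups, then the homotopy pullback $P$ has effective homotopy groups.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:five} to $\pi_{k+1}X \times \pi_{k+1}Y \to \pi_{k+1}Z \to \pi_k P \to \pi_k X \times_{\pi_k Z} \pi_k Y \to 1$.
\end{proof}

\begin{definition}
A \emph{$q$-approximation} of $X$ is a finite simplicial set $K$ with a $q$-connected map $K \to \Ex X$. We say $X$ is of \emph{effectively finite type} if we can compute a $q$-approximation for each $q$.
\end{definition}

After subdividing we may take $K$ to be a simplicial complex when this is convenient.

\begin{lemma}\label{lem:eft}
Spaces of effectively finite type are closed under the following operations:
\begin{enumerate}[\indent (a)]
\item passing along a weak equivalence in either direction,
\item homotopy pushouts,
\item taking the diagonal of a simplicial space,
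\item passing to the total space from the fibre and the connected base of a fibration sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), an approximation of the target lifts up to homotopy to the source, and the lift and homotopy are found by search.

For (b), given $X \leftarrow A \to Y$ choose $q$-approximations $K_X,K_A,K_Y$, and replace $K_A$ by its $q$-skeleton. After subdividing $K_A$, its maps to $\Ex X$ and $\Ex Y$ lift up to homotopy to $K_X$ and $K_Y$. We find these data by search, and the resulting double mapping cylinder is a $q$-approximation.

For (c), the $q$-skeleton of the fat realisation of $X_\bullet$ has a $q$-connected map to the diagonal. It is built by finitely many homotopy pushouts along $X_p \times \partial\Delta^p \to X_p \times \Delta^p$, so (b) applies.

For (d), let $E \to B$ be a Kan fibration of Kan complexes, and write $E_K$ for its pullback along a map from a finite simplicial set $K$. If $K$ is a $q$-approximation then $E_K \to E$ is $q$-connected, so it suffices to show that each $E_K$ is of effectively finite type. This holds for $K = \Delta^p$ by (a), after searching for an edge from a vertex of this simplex to the basepoint. The general case follows from (b), by induction on the dimension and the number of simplices of $K$.
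\end{proof}

The next lemma is the counterpart of the comparison of homotopy and homology in \cite[Section 2.2]{KRW}.

\begin{lemma}\label{lem:serre}
Let $X$ be connected.
\begin{enumerate}[\indent (a)]
\item If $X$ is of effectively finite type, then its homology groups are effective. If moreover $\pi_1 X$ is finite, then its homotopy groups are effective.
\item If $X$ is simply-connected, and either its homotopy groups or its homology groups are effective, then it is of effectively finite type.
\item If $X$ has effective homotopy groups and $\pi_1 X$ is abelian, then it is of effectively finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we may assume that $X$ is finite, and the first claim is clear. For the second, coset enumeration computes $\pi_1 X$ and the universal cover, so we may assume that $X$ is simply-connected. Then the isomorphism type of $\pi_k X$ is computed in \cite{Brown}, and explicit generators in \cite{FFWZ}. Enumerate relations between these generators until the abelian group they present has the right isomorphism type. As finitely generated abelian groups are Hopfian, this is a presentation.

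For (b), a point is a $1$-approximation. Given a simply-connected $q$-approximation $K$, the group $\pi_{q+1}(X,K) \cong H_{q+1}(X,K)$ is effective, by part (a) for $K$ and Lemma \ref{lem:five} applied to one of the two long exact sequences of the pair. Attaching cells along its generators gives a simply-connected $(q+1)$-approximation.

For (c), we may assume that $X$ is Kan. Joining each vertex to the basepoint by search, and solving the word problem in $\pi_1 X$, gives a computable map $X \to B\pi_1 X$. Its target is equivalent to a product of circles and nerves of finite groups, so is of effectively finite type. So is its homotopy fibre by (b), and we apply Lemma \ref{lem:eft} (d).
\end{proof}

Finally, we explain how to solve for the fibre of a fibration.

\begin{lemma}\label{lem:fibre}
Let $E \to B$ be a map with homotopy fibre $F$. Suppose that $B$ is connected and of effectively finite type, that $\pi_1 B$ acts trivially on $H_*(F)$, and that $H_i(E)$ is effective for $i \leq q+1$. Then $H_i(F)$ is effective for $i \leq q$.
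\end{lemma}

\begin{proof}
By induction we may assume that $H_i(F)$ is effective for $i<q$. Pulling back to a $(q+2)$-approximation, we may assume that $E \to B$ is a Kan fibration and $B$ is finite. Let $E^p$ be the preimage of the $p$-skeleton. The usual identification of $H_i(E^p,E^{p-1})$ with a finite sum of copies of $H_{i-p}(F)$ is composed of induced maps, connecting maps and their inverses, so it is computable. Hence this group is effective for $i-p<q$. By induction over $p \geq 2$, the exact sequences of the triples $(E^p,E^{p-1},E^1)$ show that $H_i(E^p,E^1)$ is effective for $i \leq q+1$. The exact sequence
\[H_{q+1}(E) \lra H_{q+1}(E,E^1) \lra H_q(E^1) \lra H_q(E) \lra H_q(E,E^1)\]
then shows that $H_q(E^1)$ is effective.

Let $T \subset B$ be a maximal tree, so that $E_T \simeq F$. The connecting map $H_{q+1}(E^1,E_T) \to H_q(E_T)$ vanishes because the monodromy is trivial. Thus $H_q(F)$ is the kernel of $H_q(E^1) \to H_q(E^1,E_T)$. The target is a finite sum of copies of $H_{q-1}(F)$, so this kernel is effective.
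\end{proof}

\begin{corollary}\label{cor:hspace}
If a connected space $X$ has the homotopy type of an $H$-space and has effective homology groups, then it has effective homotopy groups and is of effectively finite type.
\end{corollary}

\begin{proof}
The group $\pi_1 X = H_1(X)$ is effective, and acts trivially on the homology of the universal cover. Lemma \ref{lem:fibre} for $X \to B\pi_1 X$ shows that this homology is effective. Now apply Lemma \ref{lem:serre} (b) and (a) to the universal cover, and (c) to $X$.
\end{proof}

\section{Semialgebraic models}\label{sec:models}

The goal of this section is to realise the spaces we need as enumerated spaces. \emph{Semialgebraic} sets and maps are always defined by polynomials with rational coefficients. By Tarski's theorem first-order statements about them are decidable, and they can be triangulated by an algorithm; see \cite{BPR} for both facts. In particular equality of semialgebraic maps is decidable, so each has a least code.

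For a semialgebraic set $Z$, let $S(Z)$ be the simplicial set of continuous semialgebraic maps $\Delta^p \to Z$. This is an enumerated Kan complex, and is weakly equivalent to the singular complex of $Z$ \cite[Chapter III]{DK}. It is of effectively finite type: triangulation identifies $Z$ with a union of open simplices of a finite complex, and this deformation retracts to a subcomplex of the barycentric subdivision.

\subsection{Arithmetic groups}

\begin{proposition}\label{prop:arithmetic}
Let $\mathbf{G}$ be one of $\GL_g$, $\mr{Sp}_{2g}$, $\mr{O}_{g,g}$, and let $G \leq \mathbf{G}(\bZ)$ be a subgroup of finite index given by a membership test. Then $BG$ is of effectively finite type.
\end{proposition}

\begin{proof}
Consider the standard embedding $\mathbf{G} \subset \GL_m$, which is closed under transposition. The symmetric space $Y = \{hh^T \mid h \in \mathbf{G}(\bR)\}$ is a contractible semialgebraic set of positive definite forms. Reduction theory provides an explicit open semialgebraic set $\fS$ of positive definite forms, a Siegel set, with the following properties:
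\begin{enumerate}[\indent (i)]
\item its $\GL_m(\bZ)$-translates cover all positive definite forms;
\item the set $\Sigma = \{\gamma \in \GL_m(\bZ) \mid \gamma\fS \cap \fS \neq \varnothing\}$ is finite, with a computable bound on the entries of its elements;
\item the set $I = \{\gamma \in \GL_m(\bZ) \mid \gamma\fS \cap Y \neq \varnothing\}$ is a finite union of cosets $G\gamma$.
\end{enumerate}
Here (i) and (ii) are the theorems of Hermite and Siegel \cite[\S\S 1, 2, 4]{Borel}, whose constants are effective (cf.~\cite{GS}), and (iii) is the finiteness lemma of Borel and Harish-Chandra \cite[5.4, 6.5]{BHC}. We need no bound in (iii). Indeed, membership of $\Sigma$ and of $I$ is decidable. Start with one element of $I$, and repeatedly adjoin those products $\gamma\sigma$, with $\gamma$ already listed and $\sigma \in \Sigma$, which lie in $I$ and in a new coset. This terminates by (iii), and finds every coset since $Y$ is connected.

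Now form the simplicial space
\[C_p = \coprod_{(\gamma_0,\ldots,\gamma_p) \in I^{p+1}} S(Y \cap \gamma_0\fS \cap \cdots \cap \gamma_p\fS).\]
Its diagonal $C$ is weakly equivalent to $Y$ and has a free $G$-action, so there are weak equivalences $C/G \leftarrow B(\ast,G,C) \to BG$. The non-empty summands of $C_p/G$ have $\gamma_0$ among our representatives and $\gamma_i \in \gamma_0\Sigma$, so we can list them all. The claim follows from Lemma \ref{lem:eft} (c).
\end{proof}

\subsection{Diffeomorphisms and embeddings}

By a \emph{manifold} we shall mean a connected compact semialgebraic $C^3$-submanifold $M \subset [0,\infty) \times \bR^{m-1}$ whose boundary is its intersection with $\{0\} \times \bR^{m-1}$, and which is a product near there. Every connected compact smooth manifold has such a model \cite{Nash,Shiota}. We work with $C^2$-maps; by the usual smoothing arguments this does not change the weak homotopy type of spaces of diffeomorphisms or embeddings.

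Let $K_0,K_1 \subset L$ be closed semialgebraic subsets of $M$, where $K_1 \subset \partial M$ and the frontier of $K_1$ in $\partial M$ lies in $K_0$. Consider the simplicial set whose $p$-simplices are germs along $\Delta^p \times L$ of continuous families, parametrised by $\Delta^p$, of $C^2$-embeddings of a neighbourhood of $L$ into $M$, which are the identity near $K_0$ and send $K_1$ into $\partial M$. Its \emph{semialgebraic model} consists of those families which are semialgebraic.

\begin{lemma}\label{lem:approx}
The semialgebraic model is an enumerated space, and its inclusion is a weak equivalence.
\end{lemma}

\begin{proof}
The conditions defining a simplex, and equality of two germs, are first-order. This gives the first claim. Both simplicial sets are Kan, so for the second we must deform a family $f$ which is semialgebraic over $\partial\Delta^p$ to a semialgebraic one, relative to $\partial\Delta^p$. We may assume that $f$ is semialgebraic over a neighbourhood of $\partial\Delta^p$.

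View $f$ as a map to $\bR^m$. It is the identity near $K_0$, and its first coordinate is non-negative and vanishes on $K_1$. These conditions are preserved by convex combinations. Near any point of $\Delta^p \times L$ we can approximate $f$, with two derivatives along $M$, by a semialgebraic map satisfying them. Near $\partial\Delta^p$ or $K_0$ we use $f$ itself. Near other points of $K_1$ we take a polynomial approximation and subtract from its first coordinate the value at the nearest boundary point; the result is non-negative since its normal derivative is positive. Elsewhere we add a small positive constant to the first coordinate of a polynomial approximation. Glue these to a map $f'$ using a semialgebraic $C^2$ partition of unity.

The nearest point retraction $r$ onto $M$ is semialgebraic and $C^2$, and preserves the first coordinate near $\partial M$. As being an embedding is an open condition, $r((1-u)f+uf')$ for $u \in [0,1]$ is the required deformation.
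\end{proof}

Henceforth all spaces of diffeomorphisms and embeddings denote their semialgebraic models; for example $\Diff_\partial(M)$ is the case $L=M$, $K_0 = \partial M$. Composition, inversion, restriction, extension by the identity and taking derivatives are computable. The union of those path components which are hit by a computable map is again an enumerated space. A bundle over a finite complex $K$ is given by a simplicial map $K \to B\Diff_\partial(M)$, that is, by semialgebraic transition functions. For the standard handlebodies which appear below we fix models, with their handle structures, which are assembled from products of discs using piecewise polynomial roundings.

\section{Spaces of embeddings}\label{sec:embeddings}

In this section we prove that spaces of embeddings of codimension at least three have effective homotopy groups, and use this to reduce Theorem \ref{thm:main} to the case of discs. Throughout, $M$ is a simply-connected manifold of dimension $d \geq 6$.

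\subsection{Embedding calculus}

By a \emph{triangulation} of $M$ we mean a semialgebraic $C^2$-triangulation in the sense of Whitehead. One exists, by composing a secant approximation to an arbitrary $C^2$-triangulation \cite[Chapter II]{Munkres} with the retraction $r$, and so one can be found by search. For a subcomplex $L \supset \partial M$, let $E(L)$ be the space of germs along $L$ of embeddings into $M$ which are the identity near $\partial M$, based at the inclusion. It is weakly equivalent to the space of embeddings relative to $\partial M$ of a smooth regular neighbourhood of $L$ \cite{Hirsch}. We use two facts.
\begin{enumerate}[\indent (E1)]
\item If $L$ collapses to $L' \supset \partial M$, then $E(L) \to E(L')$ is a weak equivalence.
\item Let $\sigma_1,\ldots,\sigma_m$, with $m \geq 2$, be distinct maximal simplices of $L$ of dimension $p \leq d-3$. For $T \subset \{1,\ldots,m\}$ let $L_T$ be obtained from $L$ by removing the interiors of the $\sigma_i$ with $i \in T$. Then the cube $T \mapsto E(L_T)$ is $(3-d+m(d-2-p))$-cartesian.
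\end{enumerate}
The first is uniqueness of regular neighbourhoods. The second is the multiple disjunction theorem of Goodwillie and Klein \cite[Theorem B]{GK}, in the form used in \cite[Section 2]{GW}, since the $\sigma_i$ correspond to disjoint $p$-handles of a regular neighbourhood.

\begin{proposition}\label{prop:emb}
If all simplices of $L$ not contained in $\partial M$ have dimension at most $d-3$, then $E(L)$ has effective homotopy groups.
\end{proposition}

\begin{proof}
We follow the induction by which Goodwillie and Weiss \cite{GW} prove convergence of the Taylor tower. Let $p$ be the largest dimension of a simplex of $L$ not in $\partial M$, and $c$ be the number of such $p$-simplices. The algorithm is a recursion over $(p,c)$, ordered lexicographically.

If $L$ is the union of $\partial M$ and a finite set, then taking derivatives gives a weak equivalence $E(L) \to S(Z)$, where $Z$ is a space of ordered configurations of framed points in the interior of $M$. The underlying configuration space is simply-connected, so the components of $Z$ have finite fundamental group and Lemma \ref{lem:serre} (a) applies.

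Suppose that $p \geq 1$ and that we wish to compute $\pi_k$. Put $m = k+d$. Choose a $p$-simplex $\sigma$ of $L$ not in $\partial M$, and perform stellar subdivisions at barycentres of $p$-simplices inside $\sigma$ until it contains distinct $p$-simplices $\sigma_1,\ldots,\sigma_m$. By (E2) the map
\[E(L) \lra \underset{T \neq \varnothing}{\mr{holim}}\, E(L_T)\]
is an isomorphism on $\pi_k$. If $T \neq \varnothing$, the remaining $p$-simplices inside $\sigma$ can be collapsed one at a time across interior faces, starting next to a removed simplex. By (E1) and induction, $E(L_T)$ therefore has effective homotopy groups. The homotopy limit of a punctured cube is an iterated homotopy pullback, so we conclude by Lemma \ref{lem:pullback}.
\end{proof}

For a manifold $N$ embedded with codimension zero in the interior of $M$, let us write
\[\Phi(M,N) \coloneqq B(\Diff_\partial(M),\Diff_\partial(N),\ast),\]
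a model for the homotopy fibre of $B\Diff_\partial(N) \to B\Diff_\partial(M)$.

\begin{corollary}\label{cor:relative}
If $N$ and $\partial N$ are simply-connected and $H_2(N) \to H_2(M)$ is surjective, then $\Phi(M,N)$ has effective homotopy groups.
\end{corollary}

\begin{proof}
The complement $P = M \setminus \mr{int}(N)$ is simply-connected and $(P,\partial N)$ is $2$-connected. By \cite{WallConn}, $P$ is built on $\partial N$ from handles of index $\geq 3$, and so on $\partial M$ from handles of index $\leq d-3$. Collapsing these to their cores, we see that some subdivision of a triangulation of $M$ has a subcomplex $L$ as in Proposition \ref{prop:emb} which is disjoint from $N$, is simply-connected, and for which $L \to P$ is a homology isomorphism. After a small perturbation the subdivision has rational vertices. These conditions are semi-decidable, so such an $L$ is found by search.

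By general position and excision, the complement in $P$ of a regular neighbourhood of any such $L$ is a simply-connected $h$-cobordism, and hence is a collar on $\partial N$. Isotopy extension then shows that the restriction map $\Phi(M,N) \to E(L)$ is a weak equivalence onto a union of path components.
\end{proof}

\subsection{Reduction to discs}

Passing to a thickened $2$-skeleton is a device used in \cite{BKK}, and the following comparison with a disc is of the kind used in \cite{KK}.

\begin{proposition}\label{prop:reduction}
Suppose that $B\Diff_\partial(D^d)$ has effective homotopy groups and that $M$ is spin. Then $\pi_k(B\Diff_\partial(M))$ is effective for $k \geq 2$.
\end{proposition}

\begin{proof}
As $M$ is spin, $H_2(M)$ is generated by disjointly embedded spheres with trivial normal bundles. So for some $b$ there is an embedding of $N = \natural^b S^2 \times D^{d-2}$ into the interior of $M$ which is surjective on $H_2$. It can be approximated by a semialgebraic one, which we find by search. There is also a standard embedding $N \subset D^d$, and Corollary \ref{cor:relative} applies to both.

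As $N$ contains a disc, the map $B\Diff_\partial(N) \to B\Diff_\partial(D^d)$ has a section up to homotopy. Thus for $k \geq 1$ there are exact sequences
\begin{equation}\label{eqn:split}
1 \lra \pi_k\Phi(D^d,N) \lra \pi_k B\Diff_\partial(N) \lra \pi_k B\Diff_\partial(D^d) \lra 1,
\end{equation}
and $B\Diff_\partial(N)$ has effective homotopy groups. For $k \geq 2$ we apply Lemma \ref{lem:five} to
\[\pi_k\Phi(M,N) \to \pi_k B\Diff_\partial(N) \to \pi_k B\Diff_\partial(M) \to \pi_{k-1}\Phi(M,N) \to \pi_{k-1}B\Diff_\partial(N). \qedhere\]
\end{proof}

\section{Spaces of self-embeddings}\label{sec:self}

We now exhibit $B\Diff_\partial(D^d)$ as the fibre of a map to which Lemma \ref{lem:fibre} applies, and verify the three hypotheses of that lemma in turn. Let
\[X \coloneqq \begin{cases} W_{g,1} & \text{if $d = 2n \geq 6$,} \\ V_g \coloneqq \natural^g S^n \times D^{n+1} & \text{if $d=2n+1 \geq 9$.}\end{cases}\]
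Fix a $(d-1)$-disc $D \subset \partial X$ and let $\partial_1 X$ be the closure of its complement. This is a disc if $d$ is even, and is $W_{g,1}$ if $d$ is odd. Let $\cE_\partial$ be the monoid of embeddings $X \hookrightarrow X$ which are the identity near $\partial_1 X$.

\begin{definition}
If $d$ is even, let $\cD = \Diff_\partial(X)$, and let $\cE \subset \cE_\partial$ consist of the path components which meet $\cD$. If $d$ is odd, let $\cD$ be the group of diffeomorphisms of $X$ which are the identity near $D$. In this case let $\cE$ be the monoid of self-embeddings which are the identity near $\partial D$, restrict to a diffeomorphism of $\partial_1 X$, and are isotopic through such embeddings to an element of $\cD$.
\end{definition}

In both cases $\cE$ is group-like and contains $\cD$.

\subsection{The Weiss fibration sequence}

Choose a half-disc $U \subset X$ which meets the boundary in the interior of $D$. Let $s \in \cE_\partial$ be supported in $U$ and push the boundary inwards there. Choose a disc $D^d$ in the interior of $U$ disjoint from $s(X)$, and put $A = \Diff_\partial(D^d) \leq \Diff_\partial(X)$. Then $as=s$ for $a \in A$, and by isotopy extension
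\begin{equation}\label{eqn:weiss}
A \lra \Diff_\partial(X) \xrightarrow{\varphi \mapsto \varphi s} \cE_\partial
\end{equation}
is a homotopy fibre sequence; see \cite[Section 4]{Kupers}. If $d$ is odd, restriction to $\partial_1 X$ gives compatible homotopy fibre sequences
\begin{equation}\label{eqn:restrict}
\Diff_\partial(X) \lra \cD \lra \Diff_\partial(W_{g,1}), \qquad \cE_\partial \cap \cE \lra \cE \lra \Diff_\partial(W_{g,1}).
\end{equation}
Hence $A \to \cD \to \cE$, with second map $\varphi \mapsto \varphi s$, is a homotopy fibre sequence for either parity of $d$. For even $d$ the following is a consequence of the delooping in \cite[Theorem 4.17]{Kupers}; we give an argument which also supplies a computable map.

\begin{lemma}\label{lem:weiss}
The homotopy fibre of $B\cD \to B\cE$ is related to $BA$ by computable weak equivalences, and $\pi_1(B\cE)$ acts trivially on its homology.
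\end{lemma}

\begin{proof}
As $\cE$ is group-like, the homotopy fibre is naturally equivalent to $F = B(\ast,\cD,\cE)$, with monodromy given by right multiplication. This is the nerve of the simplicial category with objects $e \in \cE$ and morphisms $\varphi \colon e \to \varphi e$. Including $A$ as automorphisms of $s$ gives a computable map $\iota \colon BA \to F$. It is a weak equivalence by the fibre sequence above and surjectivity of $\pi_0\cD \to \pi_0\cE$.

Each element of $\pi_0\cE$ is represented by some $\varphi \in \cD$ which is the identity on $U$, and so commutes with $s$ and with $A$. The morphism $\varphi \colon s \to \varphi s = s\varphi$ is then a natural transformation from $\iota$ to its right translate by $\varphi$. Thus this translation is homotopic to the identity.
\end{proof}

\subsection{The group of path components}

Write $H = H_n(W_{g,1})$, and let $S\pi_n(SO(n))$ be the image of $\pi_n(SO(n)) \to \pi_n(SO(n+1))$. Let $G'_g$ be $\mr{O}_{g,g}(\bZ)$ for $n$ even, $\mr{Sp}_{2g}(\bZ)$ for $n=3,7$, and otherwise the subgroup of $\mr{Sp}_{2g}(\bZ)$ preserving the quadratic form $\sum x_iy_i \bmod 2$.

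For $d=2n$, Kreck's theorem \cite{Kreck} gives an extension
\begin{equation}\label{eqn:kreck}
1 \lra \Hom(H,S\pi_n(SO(n))) \lra \pi_0\cE \lra G'_g \lra 1,
\end{equation}
as explained in \cite[Section 3.2]{KRW}. An element which fixes the $2g$ core spheres pointwise corresponds to the homomorphism recording its derivative on their once-stabilised normal bundles.

For $d=2n+1$, let $H_0 = \ker(H \to H_n(V_g))$ and let $P_g \leq G'_g$ be its stabiliser. Restriction to $W_{g,1}$ embeds $\pi_0\cD$ into the middle group of \eqref{eqn:kreck}, as an extension of $P_g$ by the subgroup $\Hom(H/H_0,S\pi_n(SO(n)))$; see \cite[Section 3]{Krannich}, and \cite{WallDiff} for the original classification. This restriction factors through the surjection $\pi_0\cD \to \pi_0\cE$, which is therefore an isomorphism.

Put $G = G'_g$ for $d$ even and $G = P_g$ for $d$ odd. The action on $H$ is a computable homomorphism $\cE \to G$, and we let $\mr{Tor}\,\cE$ be the preimage of the identity.

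\begin{lemma}\label{lem:pizero}
The abelian group $\pi_0(\mr{Tor}\,\cE)$ is effective.
\end{lemma}

\begin{proof}
The group $S\pi_n(SO(n))$ is effective by Lemmas \ref{lem:serre} (a) and \ref{lem:five} (a). Let $d$ be even. Given a class in $\pi_n(SO(n))$, search for a semialgebraic $C^2$ representative $\alpha \colon D^n \to SO(n)$ which is the identity near the boundary. Take the $0$-handle of $W_{g,1}$ to contain $\partial_1 X$, and twist the $i$th handle $D^n \times D^n$ by $(x,y) \mapsto (x,\alpha(x)y)$. This twist lies in $\cE$: the obstruction is an element of the inertia group of $\#^g S^n \times S^n$, which is trivial \cite{Kosinski}. In \eqref{eqn:kreck} it has value the stabilisation of $\alpha$ on the $i$th core, and zero on the others. So the isomorphism $\Hom(H,S\pi_n(SO(n))) \to \pi_0(\mr{Tor}\,\cE)$ is computable.

If $d$ is odd, restriction to $W_{g,1}$ followed by the inverse of this isomorphism is a computable isomorphism onto the effective group $\Hom(H/H_0,S\pi_n(SO(n)))$.
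\end{proof}

\subsection{The base}

\begin{proposition}\label{prop:base}
If $d$ is odd, suppose that $B\Diff_\partial(D^{d-1})$ has effective homotopy groups. Then, for either parity, $B\mr{Tor}\,\cE$ and $B\cE$ are of effectively finite type.
\end{proposition}

\begin{proof}
We first show that $\pi_k\cE$ is effective for $k \geq 1$. By \eqref{eqn:weiss} there is a computable isomorphism $\pi_k\Phi(X,D^d) \cong \pi_k\cE_\partial$. As $X$ is $2$-connected these groups are effective by Corollary \ref{cor:relative}, which settles the case of even $d$.

If $d$ is odd then $\pi_k\Diff_\partial(W_{g,1})$ is effective for $k \geq 1$ by Proposition \ref{prop:reduction}, and \eqref{eqn:restrict} gives an exact sequence
\[\pi_{k+1}\Diff_\partial(W_{g,1}) \lra \pi_k\cE_\partial \lra \pi_k\cE \lra \pi_k\Diff_\partial(W_{g,1}) \lra \pi_{k-1}\cE_\partial.\]
This settles $k \geq 2$. For $k=1$, by \eqref{eqn:restrict} we may replace the last term by the image of $\pi_0\Diff_\partial(V_g)$ in it, which by \eqref{eqn:weiss} is $\pi_0\Diff_\partial(V_g)/\pi_0 A$. Embed $V_g$ in a larger disc $D^d$ in the standard way. The sequence \eqref{eqn:split} for $N = V_g$ is split by $A$, so it gives a computable isomorphism from $\pi_1\Phi(D^d,V_g)$ to this quotient. The quotient is thus effective by Corollary \ref{cor:relative}, and hence so is $\pi_1\cE$.

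Together with Lemma \ref{lem:pizero}, this shows that $B\mr{Tor}\,\cE$ has effective homotopy groups and abelian fundamental group. By Lemma \ref{lem:serre} (c) it is of effectively finite type. So is $BG$: for $G'_g$ this is Proposition \ref{prop:arithmetic}, while $P_g$ is an extension of $\GL_g(\bZ)$ by an explicit lattice of symmetric or skew-symmetric matrices, so we also use Lemma \ref{lem:eft} (d). Finally we apply Lemma \ref{lem:eft} (d) to $B\mr{Tor}\,\cE \to B\cE \to BG$.
\end{proof}

\subsection{The total space}

Let $\theta \colon BO(d)\langle n \rangle \to BO(d)$ be the $n$-connected cover and $\gamma$ be the universal bundle. For $d$ even let $\mathbf{T}$ be the Thom spectrum of $-\theta^*\gamma$. For $d$ odd let it be the Thom spectrum of $-\theta^*\gamma$ over the disc bundle of $\theta^*\gamma$ relative to the sphere bundle, which is equivalent to $\Sigma^\infty BO(d)\langle n \rangle_+$.

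\begin{theorem}[Galatius--Randal-Williams, Botvinnik--Perlmutter, Perlmutter]\label{thm:stable}
For $g \geq 2i+6$, the parametrised Pontryagin--Thom map $B\cD \to \Omega^\infty\mathbf{T}$ induces an isomorphism on $H_i$ onto the path component which it hits.
\end{theorem}

For $d \geq 6$ even this is \cite{GRW14,GRW18}, where the fibres are closed up by a disc. For $d \geq 9$ odd it is \cite[Theorem A]{BP} together with \cite{Perlmutter}; see also \cite[Section 1]{LF} for the description of the map as the Pontryagin--Thom construction for pairs. The ranges in these papers are slightly better.

\begin{proposition}\label{prop:total}
For $g \geq 2i+6$ the group $H_i(B\cD)$ is effective.
\end{proposition}

\begin{proof}
We first replace the target by an enumerated space. The Grassmannian $\mr{Gr}_d(\bR^m)$ has effective homotopy groups by Lemma \ref{lem:serre} (a). Its $n$-connected cover is modelled by those simplices of $S(\mr{Gr}_d(\bR^m))$ whose $n$-skeleton is at the basepoint, and is of effectively finite type by Lemma \ref{lem:serre} (b). Put $q = i+d+3$ and $m = q+d+2$. We can then compute a finite polyhedron $B'$ with a semialgebraic map to $\mr{Gr}_d(\bR^m)$, together with a $q$-connected lift $B' \to BO(d)\langle n \rangle$.

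Defining $\mathbf{T}'$ as we did $\mathbf{T}$, but over $B'$, gives an $(i+2)$-connected map $\mathbf{T}' \to \mathbf{T}$. We have $\mathbf{T}' = \Sigma^{\infty-m}T'$ for a compact semialgebraic Thom space $T'$. By Freudenthal's theorem we can compute a $t$ such that $\Omega^{m+t}\Sigma^t T' \to \Omega^\infty\mathbf{T}$ is $(i+2)$-connected; we also take $t > 2(i+d)+2$. Let $Y$ be the simplicial set of semialgebraic families of based maps $S^{m+t} \to \Sigma^t T'$. Its path components have effective abelian homotopy groups by Lemma \ref{lem:serre} (a), so they have effective homology by Lemma \ref{lem:serre} (c) and (a). It remains to show that the isomorphism from $H_i(B\cD)$ to the homology of a component of $Y$ given by Theorem \ref{thm:stable} is computable.

A given cycle is carried by a map $K \to B\cD$ from a finite complex of dimension $i$. This describes a bundle $Z \to |K|$ with semialgebraic transition functions; if $d$ is even we close up its fibres. The Pontryagin--Thom map on $|K|$ is determined by the following choices:
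\begin{enumerate}[\indent (i)]
\item a fibrewise $C^2$-embedding of $Z$ in $\bR^{m+t}$, or for $d$ odd a neat one in a half-space, and a radius for a fibrewise tubular neighbourhood;
\item a map $\ell \colon Z \to B'$ and a continuous choice, for $z \in Z$, of a path in $SO(m+t)$ from the identity to a rotation carrying the vertical tangent plane at $z$ to the plane determined by $\ell(z)$;
\item for $d$ odd, a vertical vector field of length at most one which is the unit normal along the boundary.
\end{enumerate}
On the trivialised disc subbundle these are required to agree with choices fixed once and for all. They exist because $\dim Z < q$ and $t$ is large. The homotopy class of the resulting map does not depend on them, because the space of $\theta$-structures on a fibre relative to the disc is contractible. By polynomial approximation followed by retraction, as in Lemma \ref{lem:approx}, they may be taken to be semialgebraic. The conditions on them are first-order, so they are found by search. The collapse map is then given by a semialgebraic formula, which is a simplicial map $K \to Y$, and we output the image of the cycle.
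\end{proof}

\section{Proof of Theorem \ref{thm:main}, Corollary \ref{cor:bundles} and Theorem \ref{thm:torelli}}

We begin with discs.

\begin{theorem}\label{thm:disc}
For $d \geq 6$, $d \neq 7$, the space $B\Diff_\partial(D^d)$ has effective homotopy groups and is of effectively finite type.
\end{theorem}

\begin{proof}
Suppose first that $d$ is even. Given $q$, take $g = 2q+8$. By Lemma \ref{lem:weiss} and Propositions \ref{prop:base} and \ref{prop:total}, the map $B\cD \to B\cE$ satisfies the hypotheses of Lemma \ref{lem:fibre}. Hence $H_q(B\Diff_\partial(D^d))$ is effective. Boundary connected sum makes $B\Diff_\partial(D^d)$ an $H$-space, so we may apply Corollary \ref{cor:hspace}.

If $d \geq 9$ is odd, the case just proved supplies the hypothesis of Proposition \ref{prop:base}, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:disc} and Proposition \ref{prop:reduction}, the groups $\pi_k\Diff_\partial(M) \cong \pi_{k+1}B\Diff_\partial(M)$ are effective for $k \geq 1$. Their elements are named by semialgebraic families of diffeomorphisms, so this is (i). These are also the homotopy groups of the simply-connected enumerated space $B\Diff^\mr{id}_\partial(M)$, so (ii) follows from Lemma \ref{lem:serre} (b).
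\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundles}]
Let $K \to B\Diff_\partial(M)$ classify the bundle, and compute a $(\dim K+2)$-approximation $K'$ of $B\Diff^\mr{id}_\partial(M)$. As $K$ is simply-connected, after subdivision the classifying map lifts up to homotopy to $K'$, and we find a lift by search. The bundle is trivial if and only if this lift is nullhomotopic. For a map from a finite complex to a simply-connected finite complex this is decidable \cite{FV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
For discs this is Theorem \ref{thm:disc}. By Lemma \ref{lem:weiss}, both $B\Diff_\partial(W_{g,1}) \to B\cE$ and $B\mr{Tor}_\partial(W_{g,1}) \to B\mr{Tor}\,\cE$ have homotopy fibre $B\Diff_\partial(D^{2n})$. Proposition \ref{prop:base} holds for every $g$, so the result follows from Lemma \ref{lem:eft} (d).
\end{proof}

\section{Framings and the proof of Corollary \ref{cor:top}}\label{sec:framings}

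The group $\Top(d)$ has no evident enumerated model, but smoothing theory provides one for its $d$-fold loop space. Let $\mr{Fr}$ be the simplicial set of semialgebraic families of continuous framings of $D^d$ which are standard near the boundary, so that $\mr{Fr} \simeq \Omega^d O(d)$. The group $\Diff_\partial(D^d)$ acts computably on it, and we write $B\Diff^\mr{fr}_\partial(D^d)$ for the homotopy quotient. By Morlet's theorem \cite[Theorem 4.4]{BL}, \cite[Essay V]{KS}, the fibration sequence
\[\mr{Fr} \lra B\Diff^\mr{fr}_\partial(D^d) \lra B\Diff_\partial(D^d)\]
is equivalent to the restriction of $\Omega^d O(d) \to \Omega^d\Top(d) \to \Omega^d(\Top(d)/O(d))$ to the basepoint component of its base.

\begin{proof}[Proof of Corollary \ref{cor:top}]
The homotopy groups of $O(d)$ are effective by Lemma \ref{lem:serre} (a), and the connecting map $\pi_0\Diff_\partial(D^d) \to \pi_d O(d)$ is a homomorphism. By Theorem \ref{thm:disc} and Lemma \ref{lem:five}, $B\Diff^\mr{fr}_\partial(D^d)$ has effective homotopy groups. For $k>d$ this computes $\pi_k\Top(d)$, together with the homomorphism to it from $\pi_k O(d)$.

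For $k \leq d$ we use two facts valid for $m \geq 5$. The map $\pi_i O(m) \to \pi_i\Top(m)$ is injective for $i \leq m$ \cite[Proposition 5.4]{BL}, and $\pi_i(\Top(m)/O(m)) \to \pi_i(\Top/O)$ is an isomorphism for $i \leq m+1$ \cite[Essay V, \S 5]{KS}. If $9 \leq k \leq d$, they give a map of exact sequences
\[\begin{array}{ccccccccc}
 & & \pi_k O(k-1) & \lra & \pi_k\Top(k-1) & \lra & \pi_k(\Top/O) & \lra & 0 \\
 & & \downarrow & & \downarrow & & \| & & \\
0 & \lra & \pi_k O(d) & \lra & \pi_k\Top(d) & \lra & \pi_k(\Top/O) & \lra & 0.
\end{array}\]
The left square is therefore a pushout of abelian groups. Its other three corners, and the maps between them, are computable by the first paragraph.

Finally, if $k \leq 8$ then by the second fact $\pi_k\Top(d)$ is independent of $d$ for $d \geq 10$. So only finitely many groups remain. They are finitely generated, as $\pi_k(\Top/O)$ is finite, and may be built into the algorithm.
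\end{proof}

\end{document}
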